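# Steady vector fields gain a dimension: sharp thresholds for Nelson's conjecture, the chain rule and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be a time-independent divergence-free $W^{1,p}$ vector field on $\mathbb R^d$. We prove that the chain rule, and uniqueness for the continuity equation, hold for $L^q$ densities of arbitrary sign whenever $\frac1p+\frac{d-2}{(d-1)q}\le1$, excluding $(p,q)=(d-1,1)$ if $d\ge3$. For every other pair we give a continuous, compactly supported counterexample. In particular, Nelson's conjecture on the essential skew-adjointness of $v\cdot\nabla$ holds for $W^{1,p}$ fields exactly when $p\ge2-2/d$. For $d\ge3$, trajectories are unique from almost every point exactly when $p>d-1$. For planar $L^p$ fields, we show that the weak Sard property characterizes essential skew-adjointness exactly when $p\ge4$.

## 1. Introduction

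Let $v$ be a steady (time-independent) divergence-free field on $\mathbb R^d$, $d\ge2$. We study four questions.

- **Chain rule.** If $R\in L^q$ and $\operatorname{div}(Rv)=0$, is $\operatorname{div}(\beta(R)v)=0$?
- **Uniqueness.** Are $L^q$ solutions of $\partial_t\rho+\operatorname{div}(\rho v)=0$ determined by their initial data?
- **Nelson's problem.** If $v\in L^2_{\rm loc}$, is $\mathsf A=v\cdot\nabla$, with domain $C_c^\infty$, essentially skew-adjoint on $L^2$?
- **Trajectories.** Does $\dot\gamma=v(\gamma)$ have only one solution from almost every point?

### Previous results

Nelson [Ne] conjectured that $\mathsf A$ is essentially skew-adjoint for all compactly supported $v\in L^2$. Aizenman [Ai] disproved this for $d\ge3$. Gusev, Korobkov, Panov and Zamana [GKPZ] showed that essential skew-adjointness is equivalent to renormalization of $L^2$ solutions, and to their uniqueness in both time directions.

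In the plane, $v=\nabla^\perp f$. The function $f$ has the *weak Sard property* if $f_\#(\mathcal L^2\llcorner(\{\nabla f=0\}\cap E^*))\perp\mathcal L^1$, where $E^*$ is the union of the components of positive length of its level sets. This property is equivalent to uniqueness of bounded solutions. Alberti, Bianchini and Crippa [ABC] proved this for $v\in L^\infty$, and Gusev and Korobkov [GK] for $v\in L^2$. The latter paper also proves the chain rule for planar $v\in L^2$ and bounded $R$.

For $v\in W^{1,p}$, DiPerna and Lions [DL] proved uniqueness and the chain rule when $1/p+1/q\le1$. This gives Nelson's conjecture for $p\ge2$. The first nonuniqueness examples are due to Modena and Székelyhidi [MS]. For time-dependent fields the threshold is
$$\frac1p+\frac{d-1}{dq}=1.\tag{1}$$
Brué, Colombo and De Lellis [BCD] proved uniqueness of nonnegative solutions when the left side is less than $1$. Brué, Colombo and Kumar [BCK] disproved it when the left side exceeds $1$.

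The recent preprints [S1, S2] treat the sharp time-dependent range for signed solutions. I have not seen their proofs and use nothing from them. By [BCK], no uniqueness theorem that covers time-dependent fields can cross (1).

Trajectories are almost everywhere unique for $p>d$ (Caravenna and Crippa [CC]). For time-dependent fields this fails when $p<d$ [BCD], even for continuous fields (Kumar [Ku]). For steady fields and $d\ge3$, Buck and Modena [BM] showed that the chain rule can fail when $1/p+1/q>1+1/(d-1)$.

To my knowledge, the sharp range for steady Sobolev fields was not known for any of the four questions.

### New results

We assume
$$v\in W^{1,p}_{\rm loc}(\mathbb R^d;\mathbb R^d),\qquad \operatorname{div}v=0,\qquad \frac{|v|}{1+|x|}\in L^1+L^\infty.\tag{H}$$
We always use the precise representative of $v$, set to $0$ at non-Lebesgue points. We write $X_t=X(t,\cdot)$ for the DiPerna–Lions flow. Call $(p,q)\in[1,\infty]^2$ **admissible** if
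$$\frac1p+\frac{d-2}{(d-1)q}\le1,\qquad\text{and}\quad (p,q)\ne(d-1,1)\ \text{ when } d\ge3 .\tag{2}$$
This is (1) with $d$ replaced by $d-1$. In the plane every pair is admissible.

**Theorem A.** *Assume (H). In (a) and (b), let $(p,q)$ be admissible.*

*(a) Let $R\in L^q_{\rm loc}$, $Rv\in L^1_{\rm loc}$ and $\operatorname{div}(Rv)=Q\in L^1_{\rm loc}$. Then $\operatorname{div}(\beta(R)v)=\beta'(R)Q$ for every $\beta\in C^1(\mathbb R)$ such that $\beta(R)v$ and $\beta'(R)Q$ are locally integrable.*

*(b) Let $\rho\in L^1(0,T;L^q_{\rm loc})$, with $\rho v\in L^1(0,T;L^1_{\rm loc})$, be a weak solution of the continuity equation with datum $\rho_0\in L^1_{\rm loc}$. Then $\rho(t)=\rho_0\circ X_{-t}$ for a.e. $t$.*

*(c) If $p\ge2-2/d$ and $v\in L^2_{\rm loc}$, then $\mathsf A$ is essentially skew-adjoint.*

*(d) If $p>d-1$, or if $d=2$, then for a.e. $x$ every absolutely continuous solution of $\dot\gamma=v(\gamma)$, $\gamma(0)=x$, coincides with $X(\cdot,x)$.*

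**Theorem B.** *Let $d\ge3$ and let $(p,q)$ not be admissible. There are a continuous, compactly supported, divergence-free $v\in W^{1,p}$ and a compactly supported $0\le R\in L^q$ with $\operatorname{div}(Rv)=0$ such that:*

*(a) $\operatorname{div}(\beta(R)v)\ne0$ for some $\beta\in C_c^1(\mathbb R)$;*

*(b) for every $T>0$, there are two different nonnegative solutions in $C([0,T];L^q)$ with datum $R$;*

*(c) if $q\ge2$, then $\mathsf A$ is not essentially skew-adjoint;*

*(d) trajectories are nonunique from a set of positive measure.*

*If $(p,q)\neq(d-1,1)$, then moreover $v\in C^\alpha$ for all $\alpha<1$.*

Thus every exponent in Theorem A is sharp. In $\mathbb R^3$, Nelson's conjecture holds in $W^{1,p}$ exactly for $p\ge4/3$, whereas (1) stops at $3/2$. Trajectories in $\mathbb R^3$ are a.e. unique for $p>2$ instead of $p>3$, and this fails for a continuous $H^1$ field.

The last theorem settles the corresponding questions in the setting of [GK], where $v$ has no derivatives.

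**Theorem C.** *Let $2\le p\le\infty$ and $1/p+1/q\le1$. Consider fields $v=\nabla^\perp f$ with $f\in W^{1,p}(\mathbb R^2)$ compactly supported.*

*(a) If $2/p+1/q\le1$, $R\in L^q$ and $\operatorname{div}(Rv)=0$, then $\operatorname{div}(\beta(R)v)=0$ for all $\beta\in C^1$ with $\beta(R)v\in L^1$. If $p\ge4$, then $\mathsf A$ is essentially skew-adjoint if and only if $f$ has the weak Sard property.*

*(b) If $2/p+1/q>1$, this chain rule fails for some $f$ with the weak Sard property. If $p<4$, there is an $f$ with the weak Sard property for which $\mathsf A$ is not essentially skew-adjoint.*

### Method

By Smirnov's theorem, $Rv$ is a superposition of curves tangent to $\pm v$. We show that such a curve cannot leave a typical orbit. Near the orbit we use one space coordinate as time, so only the $(d-1)$-dimensional Sobolev inequality enters.

There are two obstacles. The curve may reverse direction infinitely often, and it may move sideways through regions where $v$ is far from its value on the orbit. Section 3 removes the first obstacle, and a Hausdorff content estimate removes the second.

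Comparing an arbitrary curve with a typical orbit follows [CC, BCD]. Lemma 1 uses the arguments of Hedberg [Hed] and Adams [Ad]. Merging balls is a device from Jerrard [Je] and Sandier [Sa]. Section 6 adapts the moving-cube idea of [Ku, BCK]. Section 7 uses laminates, in the spirit of Hencl's maps with zero Jacobian [Hen].

## 2. A weight and good orbits

Put $n=d-1$. We write $u_\Omega$ for the mean of $u$ on $\Omega$, and $u_r(x)=u_{B(x,r)}$. The content $\mathcal H^1_\infty(Z)$ is the infimum of the sums of radii of countable covers of $Z$ by open balls. We set $0\cdot\infty=0$.

The set $N$ of non-Lebesgue points of $v$ satisfies $\mathcal H^{n}(N)=0$, and $\mathcal H^1(N)=0$ if $p>n$ [FZ].

Under (H) there is a Borel flow $X$ with the following properties [DL, Am]. For a.e. $x$, the orbit $X(\cdot,x)$ is an integral curve from $x$ defined on $\mathbb R$. Each $X_t$ preserves Lebesgue measure, and $X_{t+s}=X_t\circ X_s$ a.e.

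By Fubini, an $L^1_{\rm loc}$ function is locally integrable along a.e. orbit. Likewise, an $L^1_{\rm loc}$-convergent sequence has a subsequence that converges in $L^1_{\rm loc}(\mathbb R)$ along a.e. orbit.

Our main goal is to show that $\operatorname{div}(Rv)=Q\in L^1_{\rm loc}$ implies
$$R\circ X_t-R=\int_0^tQ\circ X_s\,ds\quad\text{a.e., for every }t.\tag{3}$$
For $R\in L^\infty_{\rm loc}$ this is known. Indeed, by the commutator lemma [DL], the mollifications $R^\varepsilon$ satisfy $v\cdot\nabla R^\varepsilon\to Q$ in $L^1_{\rm loc}$.

If $d\ge3$ and $p=1$, admissibility forces $q=\infty$, so (3) holds. In all other cases we can lower $p$, keeping $(p,q)$ admissible, to reach one of
$$\text{Case I: }\ 1<p<n;\qquad\qquad\text{Case II: }\ n<p<\infty\ \text{ or }\ p=n=1 .$$

Call a hyperplane $H=\{x_j=\zeta\}$ *typical* if $v|_H\in W^{1,p}_{\rm loc}(H)$, with gradient the tangential part of $\nabla v$, and if, in Case II, $v|_H$ is continuous.

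Almost every $H$ is typical. To see the continuity in Case II, note that a.e. $H$ misses $N$, so $v_r\to v$ everywhere on $H$. A subsequence also converges in $W^{1,p}_{\rm loc}(H)$, hence locally uniformly on $H$.

**The weight.** In Case II let $h\equiv1$.

In Case I let $g=M|\nabla v|+\sum_jM_j|\nabla v|$. Here $M$ is the centered maximal operator over radii at most $1$, and $M_j$ is the same operator within the hyperplanes $x_j=\text{const}$. Then $g\in L^p_{\rm loc}$. Put
$$h=1+g^{(n-p)/(n-1)}.$$
Redefine $h=\infty$ on a Borel null set containing $N$, the atypical hyperplanes, and the non-Lebesgue points of $v|_H$ on typical hyperplanes $H$. Condition (2) says exactly that $q'(n-p)/(n-1)\le p$.

In both cases $h\ge1$, we may take $h$ Borel, and
$$h\in L^{q'}_{\rm loc}.\tag{4}$$

**Lemma 1.** *There is $C_0=C_0(d,p)$ such that the following hold for $0<r\le1/4$.*

*(a) If $D$ is a closed $n$-ball of radius in $(0,r]$ in a typical hyperplane, then*
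$$|v(x)-v_D|\le C_0r\Big(h(x)+r^{-n}\int_D|\nabla v|^p\,d\mathcal H^n\Big)\quad\text{for all }x\in D.$$

*(b) If $B\subset\mathbb R^d$ is a ball of radius $r$ and $L>0$, there is a set $Z$ with*
$$\mathcal H^1_\infty(Z)\le \frac{C_0}{Lr^{n}}\int_{2B}|\nabla v|^p,\qquad |v(x)-v_{2B}|\le C_0r\,(h(x)+L)\ \text{ on }B\setminus Z.$$

*Proof.* Suppose first that $p=n=1$. Then (a) is the fundamental theorem of calculus. For (b), use the capacitary inequality $\mathcal H^1_\infty(\{|u|>\lambda\})\le C\lambda^{-1}\|\nabla u\|_1$, valid for precisely represented $u\in W^{1,1}(\mathbb R^2)$ [FZ]. Apply it with $\lambda=rL$ to a cutoff of $v-v_{2B}$, and use Poincaré's inequality.

In the remaining cases let $\Omega=D$ or $\Omega=2B$, and let $\delta_i=2^{-i}\operatorname{diam}\Omega$. Poincaré's inequality on the convex sets $\Omega\cap B(x,\delta_i)$ gives, at Lebesgue points,
$$|v(x)-v_\Omega|\le C\sum_{i\ge0}\delta_i\,|\nabla v|_{\Omega\cap B(x,\delta_i)}.\tag{5}$$

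In (a), put $L=r^{-n}\int_D|\nabla v|^p$. In (b), let $Z$ consist of the $x\in B$ such that $\int_{2B\cap B(x,\delta)}|\nabla v|^p>Lr^n\delta$ for some $\delta>0$, together with $N$ in Case II. Vitali's covering lemma gives the content bound.

In (a), and in (b) off $Z$, Hölder's inequality bounds the $i$-th term of (5) by $C(Lr^n)^{1/p}\delta_i^{1-n/p}$. If $p>n$, the sum is therefore at most $CrL^{1/p}\le Cr(1+L)$.

If $1<p<n$, we may assume $h(x)<\infty$. The $i$-th term is also at most $C\delta_ig(x)$. Split the sum where the two bounds agree. By Young's inequality, it is at most
$$CrL^{1/n}g(x)^{1-p/n}\le Cr(L+h(x)).\qquad\square$$

Call $\xi\in C^1(\mathbb R;\mathbb R^d)$ a **good orbit** if $\xi'(t)=v(\xi(t))$ for every $t$, if $(h+|\nabla v|^p)\circ\xi\in L^1_{\rm loc}$, and if one of the following holds.

- **(G0)** $\xi\equiv x_0$, and $r^{-1}|v_r(x_0)|+(|\nabla v|^p)_r(x_0)$ stays bounded as $r\to0$.
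- **(G1)** $\xi'$ never vanishes, and there are $r_k\to0$ such that $v_{4r_k}\circ\xi\to\xi'$ locally uniformly and $(|\nabla v|^p)_{8r_k}\circ\xi\to|\nabla v|^p\circ\xi$ in $L^1_{\rm loc}$.

Time shifts of good orbits are good.

**Lemma 2.** *For a.e. $x$, the orbit $\xi=X(\cdot,x)$ is good.*

*Proof.* The bounded function $u=\min\{\log(1+|v|),m\}$ satisfies $|\operatorname{div}(uv)|=|v\cdot\nabla u|\le|\nabla v|$. Apply (3) to $u$ and let $m\to\infty$. It follows that $\xi'$ is locally bounded for a.e. $x$.

Choose $r_k\to0$ so that $v_{4r_k}$, $(\nabla v)_{4r_k}$ and $(|\nabla v|^p)_{8r_k}$ converge in $L^1_{\rm loc}$ along a.e. orbit. The function $v_{4r_k}$ is $C^1$, and
$$(v_{4r_k}\circ\xi)'=((\nabla v)_{4r_k}\circ\xi)\,\xi'.$$
Hence $v_{4r_k}\circ\xi\to\xi'$ in $W^{1,1}_{\rm loc}$, and so locally uniformly. Thus $\xi\in C^1$ and $\xi''=(\nabla v\circ\xi)\xi'$. By Gronwall's lemma, $\xi'$ vanishes everywhere or nowhere.

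Next, a.e. orbit avoids $N$. Consider the orbits with speed at most $V$ on $[-T-1,T+1]$, where $V\ge1$. If such an orbit meets a given ball of radius $\delta\le1$ during $[-T,T]$, it spends time at least $\delta/V$ in the doubled ball. By measure preservation, the starting points of these orbits have measure at most $C(T,V)\delta^{n}$. The claim follows since $\mathcal H^n(N)=0$.

Therefore $v(\xi(t))=\lim_k v_{4r_k}(\xi(t))=\xi'(t)$ for all $t$. Finally, by (5), the bound in (G0) holds at every common Lebesgue point of $v$ and $|\nabla v|^p$ where $v=0$. ∎

## 3. A sweeping lemma

Consider a curve that starts and ends on the same hyperplane. The next lemma bounds its displacement by the oscillation of its slope on *disjoint* balls. Disjointness will let us count the Sobolev energy of each slice only once, however often the curve crosses it.

**Lemma 3.** *Let $\Gamma=(z,y):[0,1]\to\mathbb R\times\mathbb R^n$ be absolutely continuous, with $z(0)=z(1)$. Suppose $|y-a(z)|\le\varrho$ along $\Gamma$, for some function $a$. Let $S\subset[0,1]$ be a measurable set on which $\Gamma'$ exists and $z'\ne0$. Write $b=y'/z'$.*

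*Let $K\ge0$ and a measurable $F\ge0$ have the following property. For a.e. $\zeta$ and every finite family of disjoint closed balls $D_i\subset\overline B(a(\zeta),3\varrho)$, radius zero allowed, there are vectors $b_i$ with $|b_i|\le K$ and*
$$\sum_i\sup\{|b(\tau)-b_i|:\ \tau\in S,\ z(\tau)=\zeta,\ y(\tau)\in D_i\}\le F(\zeta),$$
*where $\sup\emptyset=0$. Then*
$$|y(1)-y(0)|\le2\int_{\mathbb R}F+2(K+1)\int_{[0,1]\setminus S}|\Gamma'|.$$

*Proof.* Two intersecting closed balls lie in a ball whose radius is at most the sum of theirs. So any finite family can be *merged* into a disjoint family without increasing the sum of the radii.

Let $z_*=z(0)$. Call $\zeta\ne z_*$ *regular* if $z^{-1}(\zeta)$ is finite and $\Gamma$ is differentiable with $z'\neq0$ at each of its points. By the area formula, a.e. $\zeta$ is regular, and
$$\int\sum_{z(\tau)=\zeta}\varphi(\tau)\,d\zeta=\int_0^1\varphi\,|z'|\qquad(\varphi\ge0).\tag{6}$$
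Let $\mu=z_\#(|y'|\,d\tau)$. By (6), its singular part $\mu^s$ has mass at most $\int_{\{z'=0\}}|y'|$.

For regular $\zeta<z_*$, the set $\{z\le\zeta\}$ is a finite union of disjoint intervals $[s_j,t_j]$, which we call the *$\zeta$-excursions*. Let $W(\zeta)$ be the least sum of radii of a finite family of closed balls such that, for each $j$, the points $y(s_j)$ and $y(t_j)$ lie in a common ball.

The minimum is attained, because there are finitely many ways to group the points. Also $W\le\varrho$. By merging, there is a minimizing family of disjoint balls, each containing one of the points. These balls lie in $\overline B(a(\zeta),3\varrho)$.

*Step 1: increments of $W$.* Let $\zeta<\zeta'<z_*$ be regular. The set $\{\zeta\le z\le\zeta'\}$ is a finite union of intervals $I$. Each $y(I)$ lies in a ball of radius $\int_I|y'|$. Add these balls to a minimizing family at level $\zeta$.

The endpoints of each $\zeta'$-excursion are now linked by a chain of intersecting balls. After merging they lie in one ball. Hence
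$$W(\zeta')\le W(\zeta)+\mu([\zeta,\zeta']).$$
So $W(\zeta)-\mu((-\infty,\zeta])$ is nonincreasing on regular levels. In particular $W$ has a derivative a.e., taken along regular levels. Since $W=0$ for very negative $\zeta$,
$$W(\zeta)\le\int_{-\infty}^\zeta W'+\mu^s((-\infty,\zeta]).\tag{7}$$

*Step 2: the derivative of $W$.* Fix a regular $\zeta$ at which the hypothesis holds. Take disjoint minimizing balls $D_i$ and the corresponding vectors $b_i$. Let $m_i$ be the maximum of $|b(\tau)-b_i|$ over all $\tau$ with $z(\tau)=\zeta$ and $y(\tau)\in D_i$.

Let $\zeta+\varepsilon$ be regular, with $\varepsilon\downarrow0$. By compactness, each $(\zeta+\varepsilon)$-excursion lies in a shrinking neighborhood of a single $[s_j,t_j]$. Each of its endpoints $\tau'$ is therefore close to some $\tau\in\{s_j,t_j\}$. Since $z'(\tau)\neq0$,
$$y(\tau')=y(\tau)+\varepsilon b(\tau)+o(\varepsilon),$$
uniformly in $\tau'$.

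Translate $D_i$ by $\varepsilon b_i$ and increase its radius by $\varepsilon m_i+o(\varepsilon)$. The resulting family competes for $W(\zeta+\varepsilon)$. Thus, for a.e. $\zeta<z_*$,
$$W'(\zeta)\le\sum_im_i\le F(\zeta)+\sum_{z(\tau)=\zeta,\ \tau\notin S}(|b(\tau)|+K).\tag{8}$$

*Step 3: conclusion.* Define $W^+(\zeta')$ for $\zeta'>z_*$ in the same way, using $\{z\ge\zeta'\}$. It obeys the mirror images of (7) and (8).

For regular $\zeta<z_*<\zeta'$, the chain argument of Step 1 gives
$$|y(1)-y(0)|\le2\big(W(\zeta)+W^+(\zeta')+\mu([\zeta,\zeta'])\big).$$
Let $\zeta,\zeta'\to z_*$, and note that $\mu(\{z_*\})=\mu^s(\{z_*\})$. By (6)–(8),
$$\tfrac12|y(1)-y(0)|\le\int F+\int_{\{z'\ne0\}\setminus S}(|y'|+K|z'|)+\int_{\{z'=0\}}|y'|.\qquad\square$$

## 4. Tangent curves cannot leave a good orbit

**Proposition 4.** *Assume Case I or II, and let $\xi$ be a good orbit. Let $\gamma:[0,1]\to\mathbb R^d$ be absolutely continuous, and let $\sigma$ be a real measurable function with*
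$$\gamma(0)=\xi(0),\qquad\gamma'=\sigma\,v(\gamma)\ \text{ a.e.},\qquad\int_0^1|\sigma|\,h(\gamma)<\infty.$$
*Then $\gamma(\tau)=\xi\big(\int_0^\tau\sigma\big)$ for all $\tau$.*

*Proof.* The set of $\tau_1$ such that the identity holds on $[0,\tau_1]$ is closed, and shifts of $\xi$ are good. So it suffices to prove the identity on some interval $[0,\tau_0]$ with $\tau_0>0$.

**Stationary orbits.** Assume (G0), and apply Lemma 1(b) to $B=B(x_0,r)$ with a large fixed $L$. For all small $r$ we get $\mathcal H^1_\infty(Z)<r/4$ and $|v|\le Crh$ on $B\setminus Z$, with $C$ independent of $r$. We may take $Z$ open.

If $\gamma$ is not constant on $[0,\tau_0]$, it exits $B$ for small $r$. Before it does, $|\gamma-x_0|$ takes every value in $(0,r)$. The values taken while $\gamma\in Z$ have measure at most $r/2$. Hence
$$r/2\le Cr\int_0^{\tau_0}|\sigma|h(\gamma),$$
which is false for small $\tau_0$.

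**Moving orbits.** Assume (G1) and put $v_0=\xi'(0)$. Relabel the coordinates so that the first component $v_{0,1}$ is nonzero, and write $x=(z,y)\in\mathbb R\times\mathbb R^n$. Set
$$\omega=|v_{0,1}|/4,\qquad \mathcal V=\overline B(v_0,2\omega).$$
Let $\Theta:\mathbb R^d\to\mathbb R^n$ be bounded and Lipschitz, with $\Theta(w)=(w_2,\dots,w_d)/w_1$ on $\mathcal V$. From now on $C$ depends only on $d$, $p$ and $v_0$.

Take $\delta>0$ with $|\xi'-v_0|\le\omega/2$ on $[-3\delta,3\delta]$, and put
$$\eta=\delta+\int_{-3\delta}^{3\delta}(h+|\nabla v|^p)(\xi(t))\,dt.$$
By decreasing $\delta$, we make $\eta$ as small as needed in terms of $C$.

The arc $\xi([-2\delta,2\delta])$ is the graph of a $C$-Lipschitz function $y=a(z)$ over an interval $J_2$. Let $J_1\subset J_2$ correspond to $[-\delta,\delta]$. Choose $\tau_0>0$ so that
$$\gamma_1([0,\tau_0])\subset J_1,\qquad\int_0^{\tau_0}|\sigma|h(\gamma)\le\delta.$$

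We claim that $\gamma([0,\tau_0])$ lies on the graph. Granting this, $\gamma=\xi\circ\vartheta$ with $\vartheta=\xi_1^{-1}\circ\gamma_1$ absolutely continuous. Then $\vartheta'\,\xi'(\vartheta)=\sigma\,\xi'(\vartheta)$, so $\vartheta'=\sigma$, as required.

Suppose the claim is false. Let $r=r_k$ with $k$ large.

*Step 1: a curve in a thin tube.* Stop $\gamma$ at the first time when $|y-a(z)|=r$. Prepend the arc of $\xi$ that runs to $\xi(0)$ from the point of the graph with the same $z$ as the stopping point.

We obtain a curve $\Gamma$ in the tube $\mathcal T=\{z\in J_1,\ |y-a(z)|\le r\}$. Its endpoints have the same $z$ and are at distance $r$. Keeping the letter $\sigma$, we have
$$\Gamma'=\sigma v(\Gamma),\qquad\int|\sigma|h(\Gamma)\le\eta.\tag{9}$$

Let $U$ be the closed $6r$-neighborhood of $\xi([-2\delta,2\delta])$. Each point of $U$ lies in $B(\xi(t),8r)$ for a set of $t\in[-3\delta,3\delta]$ of measure at least $r/C$. So, by (G1),
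$$\int_U|\nabla v|^p\le Cr^n\int_{-3\delta}^{3\delta}(|\nabla v|^p)_{8r}(\xi(t))\,dt\le C\eta r^n.\tag{10}$$

*Step 2: where $v\notin\mathcal V$.* Take a maximal $r$-separated set $\{x_i\}$ in $\xi([-\delta,\delta])$. The balls $B_i=B(x_i,2r)$ cover $\mathcal T$. Their doubles lie in $U$ and have bounded overlap. By (G1), $|v_{2B_i}-v_0|\le\omega$.

Apply Lemma 1(b) to each $B_i$ with $L=\omega/(4C_0r)$. By (10), there is a set $Z$ with
$$\mathcal H^1_\infty(Z)\le C\eta r,\qquad|v-v_0|\le\tfrac32\omega+Crh\ \text{ on }\mathcal T\setminus Z.$$
Where $v\notin\mathcal V$, we have $\frac32\omega\le\frac34|v-v_0|$ and $|v|\le C|v-v_0|$. Hence
$$|v|\le Crh\quad\text{on }(\mathcal T\setminus Z)\cap\{v\notin\mathcal V\}.\tag{11}$$

*Step 3: shortcuts through $Z$.* Cover $Z$ by open balls $O_1,O_2,\dots$ with total radius at most $C\eta r$. Since $\Gamma$ has finite length, there is $m$ such that its length in $\bigcup_jO_j\setminus\bigcup_{j\le m}O_j$ is at most $\eta r$. Merge $\overline O_1,\dots,\overline O_m$ into disjoint closed balls.

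Follow $\Gamma$ until it first meets one of these balls. Replace the portion from that time to its last visit to the same ball by a segment, and continue. Each ball is used at most once.

The new curve $\widetilde\Gamma$ has the same endpoints as $\Gamma$. It consists of segments of total length at most $C\eta r$, and of finitely many nonoverlapping arcs of $\Gamma$ whose interiors avoid the merged balls. For small $\eta$ and $r$, it satisfies $z\in J_2$ and $|y-a(z)|\le2r$.

Let $S$ be the set of times in the retained arcs at which $v(\widetilde\Gamma)\in\mathcal V$ and $\widetilde\Gamma'=\sigma v(\widetilde\Gamma)\ne0$. By (9), (11) and the construction,
$$\int_{S^c}|\widetilde\Gamma'|\le C\eta r.\tag{12}$$
On $S$ we have $0<|z'|\le C|\sigma|$, and the slope is $b=\Theta(v(\widetilde\Gamma))$.

*Step 4: sweeping.* Apply Lemma 3 to $\widetilde\Gamma$, with $\varrho=2r$ and $K=\sup|\Theta|$. Given disjoint balls $D_i$ in a typical hyperplane $\{z=\zeta\}$, take $b_i=\Theta(v_{D_i})$. If $D_i$ is a point, $v_{D_i}$ means the value of $v$ there.

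By Lemma 1(a) and disjointness, the hypothesis of Lemma 3 holds with $F=0$ outside $J_2$ and
$$F(\zeta)=Cr^{1-n}\int_{|y-a(\zeta)|\le6r}|\nabla v(\zeta,y)|^p\,dy+Cr\sum_{\tau\in S,\ z(\tau)=\zeta}h(\widetilde\Gamma(\tau))\qquad(\zeta\in J_2).$$
By (10), (6) and (9), $\int F\le C\eta r$. Together with (12), Lemma 3 gives $r\le C\eta r$. This is impossible for small $\eta$. ∎

## 5. Proof of Theorem A

**Proof of (d).** We may assume Case II, where $h\equiv1$. Apply Lemma 2 and Proposition 4 with constant $\sigma$. ∎

**Proposition 5.** *If $(p,q)$ is admissible, $R\in L^q_{\rm loc}$, $Rv\in L^1_{\rm loc}$ and $\operatorname{div}(Rv)=Q\in L^1_{\rm loc}$, then (3) holds.*

*Proof.* We may assume Case I or II. We may also assume that $R$ has compact support. Indeed, multiplying by a cutoff preserves the hypotheses, and a.e. orbit is bounded on bounded time intervals. Fix Borel representatives and put $w=Rv$.

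We use Smirnov's theorem ([Sm]; see also [PS, Theorem 5.1]). Let $T$ be a finite vector measure whose divergence is a finite measure. Assume that $T$ is *acyclic*: no nonzero $\lambda T$, with $\lambda$ Borel and $0\le\lambda\le1$, is divergence-free. Then there is a finite measure $\pi$ on Lipschitz curves such that
$$T=\int\gamma_\#(\gamma'd\tau)\,d\pi,\qquad |T|=\int\gamma_\#(|\gamma'|d\tau)\,d\pi,\qquad|\operatorname{div}T|=\int(\delta_{\gamma(0)}+\delta_{\gamma(1)})\,d\pi.$$
The first two identities force almost every curve to be positively tangent to $T$.

Apply this in $\mathbb R^{1+d}$ to $T(s,x)=\mathbf 1_{(0,1)}(s)\,(|w(x)|,w(x))$. It is acyclic, as one sees by testing with the coordinate $s$. Project the curves to $\mathbb R^d$. The projected family satisfies the first two identities with $w\,dx$ in place of $T$. The laws of $\gamma(0)$ and $\gamma(1)$ are absolutely continuous.

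Thus $\gamma'=\sigma v(\gamma)$, where $\sigma=\operatorname{sign}R(\gamma)\,|\gamma'|/|v(\gamma)|$, and $\sigma=0$ where $\gamma'=0$. For bounded Borel $\varphi$,
$$\iint\varphi(\gamma)|\sigma|\,d\tau\,d\pi=\int_{\{v\ne0\}}\varphi|R|,\qquad\iint\varphi(\gamma)\sigma\,d\tau\,d\pi=\int_{\{v\neq0\}}\varphi R,\tag{13}$$
$$\int\big(\varphi(\gamma(1))-\varphi(\gamma(0))\big)\,d\pi=-\int\varphi Q.\tag{14}$$
By (4), (13) and monotone convergence, $\int|\sigma|h(\gamma)<\infty$ for $\pi$-a.e. $\gamma$.

Let $G$ be a Borel set of full measure whose points have good orbits. If $x$ and $x'=X(\theta,x)$ both lie in $G$, then
$$X(t,x')=X(t+\theta,x)\quad\text{for all }t.\tag{15}$$
This follows from Proposition 4, applied to the orbit of $x'$ and the curve $\tau\mapsto X(\theta+\tau t,x)$.

Fix $t$ and $\chi\in C_c(\mathbb R^d)$. Put
$$\varphi=\int_0^t\chi\circ X_{-s}\,ds,\qquad\psi=\chi-\chi\circ X_{-t}.$$
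For $\pi$-a.e. $\gamma$, both endpoints lie in $G$, and $\gamma(\tau)\in G$ for $|\sigma|\,d\tau$-a.e. $\tau$. By Proposition 4, $\gamma(\tau)=X(\theta(\tau),x)$, where $x=\gamma(0)$ and $\theta(\tau)=\int_0^\tau\sigma$.

The function $\theta\mapsto\int_0^t\chi(X(\theta-s,x))\,ds$ is $C^1$, with derivative $\chi(X(\theta,x))-\chi(X(\theta-t,x))$. With (15), this gives
$$\varphi(\gamma(1))-\varphi(\gamma(0))=\int_0^1\psi(\gamma)\,\sigma\,d\tau.$$
Integrate with respect to $\pi$, and note that $\psi=0$ on $G\cap\{v=0\}$. By (13) and (14), $-\int\varphi Q=\int\psi R$. Since the flow preserves measure, this is (3) tested against $\chi$. ∎

**Proof of (a).** By smooth truncation and dominated convergence, we may assume that $\beta$ is bounded. By (3), along a.e. orbit $R$ agrees a.e. with an absolutely continuous function with derivative $Q$. So for $\chi\in C_c^\infty$,
$$(\chi\beta(R))\circ X_1-\chi\beta(R)=\int_0^1\big(\chi\beta'(R)Q+\beta(R)\,v\cdot\nabla\chi\big)\circ X_s\,ds\quad\text{a.e.}$$
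Integrating in $x$ gives $\int\chi\beta'(R)Q+\beta(R)\,v\cdot\nabla\chi=0$. This argument uses only (3). ∎

**Proof of (b).** For $\psi\in C_c^\infty([0,T))$, the functions
$$R=\int\psi\rho\,dt,\qquad Q=\psi(0)\rho_0+\int\psi'\rho\,dt$$
satisfy the hypotheses of Proposition 5. Apply (3) for a countable $C^1$-dense family of $\psi$.

For a.e. $x$, it follows that the locally integrable function $u(t,s)=\rho(t,X_s(x))$ solves $\partial_tu+\partial_su=0$ with datum $\rho_0(X_s(x))$. Hence $\rho(t,X_s(x))=\rho_0(X_{s-t}(x))$ for a.e. $(t,s,x)$. The claim follows from the group property. ∎

**Proof of (c).** The pair $(p,2)$ is admissible exactly when $p\ge2-2/d$. Let $\mathsf B$ be the skew-adjoint generator of the group $u\mapsto u\circ X_t$ on $L^2$. Then $\mathsf A\subset\mathsf B$, so $-\mathsf B\subset\mathsf A^*$.

If $R\in D(\mathsf A^*)$, then $Rv\in L^1_{\rm loc}$ and $\operatorname{div}(Rv)=-\mathsf A^*R\in L^2$. By (3), $R\in D(\mathsf B)$. Hence $\mathsf A^*=-\mathsf B$ and $\overline{\mathsf A}=\mathsf B$. ∎

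## 6. Proof of Theorem B

Here $n\ge2$. We work on $\mathbb T\times\mathbb R^n$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, and embed the result in $\mathbb R^d$ at the end. Constants may depend on all fixed parameters, but not on the level $k$.

**Parameters.** A non-admissible pair is of one of two types.

(i) $q<\infty$ and $n(q-1)(p-1)<n-p$. Choose $m>n(q-1)$ with $m(p-1)<n-p$. For small $\varepsilon>0$, put $\ell=\varepsilon^m$, $\varepsilon_k=\varepsilon^k$ and $\kappa_k=\varepsilon_k^{n-p}$.

(ii) $(p,q)=(n,1)$. Put $\ell=1/3$, and let $1=\varepsilon_0>\varepsilon_1>\cdots$ decrease very fast. Put $\Lambda_k=\log\frac{\varepsilon_{k-1}}{2\sqrt n\,\varepsilon_k}\ge1$ and $\kappa_k=\Lambda_k^{1-n}$.

In both cases we can arrange that $\ell\le1/3$, that $4\sqrt n\,\varepsilon_k<\varepsilon_{k-1}$, and that
$$\sum_k(2^{1+p}\ell^{1-p})^k\kappa_k<\infty,\qquad\sum_k(2\ell)^k\varepsilon_k^{-n(q-1)}<\infty.\tag{16}$$

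**Dilation factors.** Take the symmetric Cantor set in $[0,1]$ with ratio $\ell$. It is a null set. It has $2^{k-1}$ gaps of level $k\ge1$, each of length $(1-2\ell)\ell^{k-1}$. Call $\mathbb T\setminus[0,1]$ the gap of level $0$.

For $j\ge1$, define $\theta_j\in C^\infty(\mathbb T)$ as follows. On gaps of level $k<j$, set $\theta_j=\varepsilon_k$. Each remaining closed interval contains exactly one gap $I$ of level $j$, and is flanked by gaps of levels $k^-,k^+<j$. On this interval, let $\theta_j$ pass monotonically from $\varepsilon_{k^-}$ to $\varepsilon_{k^+}$, changing only in the middle third of $I$. Then
$$1=\theta_1\ge\theta_2\ge\cdots,\qquad\theta_j\ge\varepsilon_{j-1},\qquad|\theta_j'|\le C\ell^{-j},\qquad|\theta_j''|\le C\ell^{-2j}.$$
On a gap of level $k$, only $\theta_k$ varies, and $\theta_j=\varepsilon_k$ for all $j>k$.

**Curves.** Let $r_0=1$ and $r_k=2^{-k}r_{k-1}$. Divide $P=[-\frac12,\frac12)^n$ into cells of side $r_k$, and let $c_k(x)$ be the center of the cell containing $x$. Define
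$$Y_k(t,x)=\sum_{j=1}^k\theta_j(t)\,(c_j(x)-c_{j-1}(x)),\qquad Y=\lim_kY_k.$$
Put $u_k=\ell^{-k}r_{k-1}=(2/\ell)^kr_k$. This tends to zero faster than any exponential, so $Y(\cdot,x)\in C^1$. On a gap of level $k$,
$$Y=Y_k+\varepsilon_k(x-c_k(x)),\qquad|\partial_tY_k|\le Cu_k,\qquad|\partial_t^2Y_k|\le C\ell^{-k}u_k,\tag{17}$$
and $Y=x$ on the gap of level $0$.

Summation by parts writes $Y_k$ as a convex combination:
$$Y_k=\theta_kc_k+\sum_{1\le j<k}(\theta_j-\theta_{j+1})c_j.$$
Each coordinate of $c_j(x)$ is a nondecreasing function of the same coordinate of $x$. Hence $Y_k\in\overline P$, and the values of $Y_k(t,\cdot)$ on different cells are at least $\varepsilon_{k-1}r_k$ apart.

**The field.** Let $\chi_k$ be smooth, equal to $1$ on $B(0,\sqrt n\,\varepsilon_kr_k)$, and supported in $B(0,\varepsilon_{k-1}r_k/2)$. In case (i), take a fixed bump rescaled by $\varepsilon_kr_k$. In case (ii), take a fixed profile evaluated at $\Lambda_k^{-1}\log\big(|y|/(\sqrt n\,\varepsilon_kr_k)\big)$.

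For $e\in\mathbb R^n$, the field
$$\Psi_k(y)e=\chi_ke+\frac{(y\cdot\nabla\chi_k)\,e-(e\cdot\nabla\chi_k)\,y}{n-1}$$
is divergence-free, and equals $e$ on the inner ball. In case (i), $|\nabla\Psi_k|\le C/(\varepsilon_kr_k)$. In case (ii), $|\nabla\Psi_k|\le C/(\Lambda_k|y|)$. In both cases,
$$|\Psi_k|\le C,\qquad\int|\nabla\Psi_k|^p\le C\kappa_kr_k^{n-p}.$$

For $t$ in a gap of level $k\ge1$, set
$$b_k(t,y)=\sum_{\text{cells of side }r_k}\Psi_k(y-Y_k)\,\partial_tY_k,$$
and set $b_k=0$ for other $t$. The summands have disjoint supports. The field $b_k$ is smooth, divergence-free in $y$, and supported in $\mathbb T\times[-1,1]^n$. By (17),
$$|b_k|\le Cu_k,\qquad|\nabla_{t,y}b_k|\le Cu_k\sum_{\rm cells}|\nabla\Psi_k(y-Y_k)|+C\ell^{-k}u_k.$$
The $p$-th power of the first term on the right has integral at most
$$C(2\ell)^k\,r_k^{-n}\,u_k^p\,\kappa_kr_k^{n-p}=C(2^{1+p}\ell^{1-p})^k\kappa_k.$$

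The $b_k$ have disjoint supports. So by (16), $b=\sum b_k$ converges uniformly and in $W^{1,p}(\mathbb T\times\mathbb R^n)$. In case (i), the Lipschitz constants of $b_k$ grow at most exponentially. By interpolation, the series then converges in every $C^\alpha$ with $\alpha<1$.

We have $\partial_tY=b(t,Y)$. This follows from (17) on gaps of positive level, and both sides vanish elsewhere.

**The density.** Let $R(t,\cdot)$ be the image of Lebesgue measure on $P$ under $Y(t,\cdot)$. Then $\partial_tR+\operatorname{div}_y(Rb)=0$.

On a gap of level $k$, $R(t,\cdot)$ is $\varepsilon_k^{-n}$ times the indicator of a set of measure $\varepsilon_k^n$. By (16), $R\in L^q$.

Let $V=(\phi(y),b(t,y))$, where $\phi\in C_c^\infty((-2,2)^n)$ equals $1$ on $[-1,1]^n$. Then $\operatorname{div}V=\operatorname{div}(RV)=0$. Transfer $V$ and $R$ to $\mathbb R^d$ by the volume-preserving embedding
$$(t,y)\mapsto\big(\sqrt{2y_1+6}\,\cos t,\ \sqrt{2y_1+6}\,\sin t,\ y_2,\dots,y_n\big)$$
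of $\mathbb T\times(-3,3)^n$, and extend by zero. This gives $v$ and $R$ with the stated regularity.

**The four failures.**

(a) Take $\beta\in C_c^1((0,2))$ with $\beta(1)=1$. In the coordinates $(t,y)$, the function $\beta(R)$ is the indicator of $(\mathbb T\setminus[0,1])\times P$, and $V=(1,0)$ on this set. So $\operatorname{div}(\beta(R)v)\neq0$.

By the proof of Theorem A(a), identity (3) with $Q=0$ must fail. That is, $R$ is not invariant under the flow $X$ of $v$.

(b) Both $R$ and $R\circ X_{-t}$ are solutions. By the group property, they differ on every interval $[0,T]$.

(c) We have $R\in\ker\mathsf A^*$. If $\mathsf A$ were essentially skew-adjoint, then $\mathsf A^*=-\mathsf B$, and $R$ would be invariant.

(d) The curves $s\mapsto(t+s,Y(t+s,x))$ are trajectories of $V$. If $(t,x)$ is distributed by Lebesgue measure on $\mathbb T\times P$, their position has density $R$ at every time $s$. If trajectories were a.e. unique, almost all these curves would be orbits of the flow, and $R$ would be invariant. ∎

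## 7. Proof of Theorem C

### Part (a)

This part extends the argument of [GK] to unbounded densities. We use the following facts from [GK, Theorems 1.6 and 1.7, §§2.5–2.6, Lemma 3.3, Corollary 6.7].

There is a countable decomposition $f=\sum f_i$ into compactly supported $W^{1,p}$ functions, with $\nabla f_i=\mathbf 1_{E_i}\nabla f$. The sets $E_i$ partition $\{v\ne0\}$ up to a null set. Moreover:

1. Up to an $\mathcal H^1$-null set, a.e. level set of $f_i$ is empty or is a simple closed Lipschitz curve oriented by $v/|v|$.
2. $(f_i)_\#(\mathcal L^2\llcorner E_j)\perp\mathcal L^1$ for $j\neq i$.
3. If $f$ has the weak Sard property, then $(f_i)_\#(\mathcal L^2\llcorner E_i^c)\perp\mathcal L^1$.

Let $R\in L^q$ and $\operatorname{div}(Rv)=Q\in L^1_{\rm loc}$. Assume that $Q=0$ or that $f$ has the weak Sard property.

Since $2/p+1/q\le1$, we have $Rv\in L^{p'}$. So $\varphi\,\psi(f_i)$ is a valid test function for $\varphi\in C_c^\infty(\mathbb R^2)$ and $\psi\in C_c^\infty(\mathbb R)$. As $v\cdot\nabla f_i=0$, we obtain
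$$(f_i)_\#\big((Rv\cdot\nabla\varphi+Q\varphi)\,dx\big)=0.$$
The contribution of $E_i$ is absolutely continuous by the coarea formula. The contribution of $E_i^c$ is singular by fact 2 or 3. So both vanish.

Let $\varphi$ run through a countable dense set. For a.e. $y$ we get
$$\int_{\{f_i=y\}}\frac{Rv\cdot\nabla\varphi+Q\varphi}{|v|}\,d\mathcal H^1=0\quad\text{for all }\varphi.$$
On a simple closed Lipschitz curve, this identity holds if and only if $R$ has an absolutely continuous representative with arclength derivative $Q/|v|$ [BG, Theorem 4.9].

The identity therefore also holds for the pair $(\beta(R),\beta'(R)Q)$ when $\beta'$ is bounded. Integrate in $y$ and sum over $i$:
$$\operatorname{div}(\beta(R)v)=\beta'(R)\,Q\,\mathbf 1_{\{v\ne0\}}.\tag{18}$$
For $Q=0$, truncating $\beta$ gives the chain rule.

Now let $p\ge4$ and assume the weak Sard property. It suffices to show that $\ker(\mathsf A^*\pm1)=0$. Let $R\in L^2$ satisfy $\operatorname{div}(Rv)=\pm R$.

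By (18) with $\beta(s)=s$, we have $R=0$ on $\{v=0\}$. Next take $\beta(s)=\sqrt{1+s^2}$ and integrate (18). This gives $\int R^2/\sqrt{1+R^2}=0$, so $R=0$.

Conversely, essential skew-adjointness implies uniqueness in $L^\infty_tL^2_x$ [GKPZ, Theorem 1.2]. A bounded solution with zero datum vanishes outside $\operatorname{supp}v$, so it belongs to this class and is zero. By [GK, Theorem 1.5], $f$ has the weak Sard property. ∎

### Part (b)

Here $p,q<\infty$. Define $s\ge1$ by $1/s=1/p+1/q$. The hypothesis says that $(p-1)(s-1)<1$.

Choose $m>p-1$ with $m(s-1)<1$. Then choose $\lambda>0$ so small that, with $\mu=\lambda^m$,
$$\max\{\lambda\mu,\ \lambda^{1-p}\mu,\ \lambda\mu^{1-s}\}\le\tfrac14.\tag{19}$$

For $a,b\in\mathbb R^2$, put $E(a,b)=1+|a|^p+|b|^s$. Call $(a,b)$ *terminal* if $a\ne0$ and $b=ca$ with $|c|^q\le|b|^s$. Below, piecewise affine maps are Lipschitz and may have countably many open pieces, which cover the domain up to a null set.

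**Lemma 6.** *Let $u=(f,g)$ be affine on a bounded open set $\Omega$, with $\nabla f=a$ and $\nabla g=b$. There are piecewise affine maps $\tilde u$, with the same boundary values and arbitrarily close to $u$ in the uniform norm, such that*
$$E(\nabla\tilde u)\le C_1E(a,b)\ \text{ a.e.},\qquad\int_{\{\nabla\tilde u\text{ not terminal}\}}E(\nabla\tilde u)\le\tfrac12E(a,b)\,|\Omega|.$$
*Here $C_1$ depends only on $p$ and $q$.*

*Proof.* We use the usual lamination. A scalar gradient $a=\alpha a_1+(1-\alpha)a_2$ can be split into $a_1$ and $a_2$ on proportions arbitrarily close to $\alpha$ and $1-\alpha$, with gradient within $1$ of $a$ on the rest.

To do so, exhaust the domain by squares. On each square, add the minimum of the distance to its boundary and a fine nonnegative sawtooth with gradients $a_1-a$ and $a_2-a$.

Perform the following splittings in order. Each changes only one of $f$ and $g$.

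1. Split $(a,b)$ into $(a/\lambda,b)$, with weight $\lambda$, and $(0,b)$.
2. Split $(a/\lambda,b)$ into $(a/\lambda,b/\mu)$, with weight $\mu$, and $(a/\lambda,0)$.
3. If $b\ne0$, split $(0,b)$ equally into $(\pm|b|^{s/p-1}b,\,b)$. Split any $(0,0)$ equally into $(\pm e_1,0)$.

The pairs produced in step 3 are terminal because $1-s/p=s/q$. The pair $(a/\lambda,0)$ is terminal if $a\neq0$. All gradients satisfy the pointwise bound.

Apart from layers of arbitrarily small measure, only $(a/\lambda,b/\mu)$ can be nonterminal. Its weight is $\lambda\mu$, and $\lambda\mu\,E(a/\lambda,b/\mu)\le E(a,b)/4$ by (19). ∎

Let $\Omega=(0,1)^2$. Take a piecewise affine $u_0=(f_0,g_0)$ that vanishes on $\partial\Omega$ and whose Jacobian is not a.e. zero. Choose $\varphi\in C_c^\infty(\Omega)$ with
$$\int f_0\,\nabla^\perp g_0\cdot\nabla\varphi=-\int\varphi\,\nabla^\perp g_0\cdot\nabla f_0\neq0.$$

Obtain $u_{k+1}$ from $u_k$ by applying Lemma 6 on every nonterminal piece, with uniform error at most $2^{-k-1}\varepsilon$. Let $N_k$ be the nonterminal set of $u_k$, and let $E_0=\int_\Omega E(\nabla u_0)$. Then
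$$|N_k|\le\int_{N_k}E(\nabla u_k)\le2^{-k}E_0,\qquad\int_{N_k}E(\nabla u_{k+1})\le C_12^{-k}E_0.$$
So $u_k$ converges, uniformly and in $W_0^{1,p}\times W_0^{1,s}$, to a map $u=(f,g)$. Near a.e. point of $\Omega$, the map $u$ is affine with terminal gradient. Moreover,
$$\|u-u_0\|_\infty\le\varepsilon,\qquad\int_\Omega E(\nabla u)\le(1+2C_1)E_0.$$

Extend $u$ by zero and put $v=\nabla^\perp f$. Then $\nabla g=R\nabla f$ with $|R|^q\le|\nabla g|^s$. Hence $R\in L^q$, and $Rv=\nabla^\perp g$ is divergence-free.

Up to a null set, the critical set of $f$ is $\mathbb R^2\setminus\Omega$, where $f=0$. So $f$ has the weak Sard property.

Integration by parts gives
$$\int(f\nabla^\perp g-f_0\nabla^\perp g_0)\cdot\nabla\varphi=\int\big((f-f_0)\nabla^\perp g-(g-g_0)\nabla^\perp f_0\big)\cdot\nabla\varphi=O(\varepsilon).$$
For small $\varepsilon$ we therefore have
$$\int fR\,v\cdot\nabla\varphi\ne0.\tag{20}$$

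Let $\beta_j(t)=j\tanh(t/j)$, and suppose that $\operatorname{div}(\beta_j(R)v)=0$ for all $j$. Since $\beta_j(R)v\in L^2$, we may test with $f\varphi\in W^{1,2}$. As $v\cdot\nabla f=0$, this gives $\int f\beta_j(R)\,v\cdot\nabla\varphi=0$. Letting $j\to\infty$ contradicts (20). So the chain rule fails.

Finally, if $2\le p<4$, take $q=2$. Then $R$ is a stationary $L^2$ solution that is not renormalized. By [GKPZ, Theorem 1.2], $\mathsf A$ is not essentially skew-adjoint. ∎
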